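\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathsf{e}}

\begin{document}
\title[Wave operators and a.c. spectrum of Dirac operator]{Wave operators and the absolutely continuous spectrum of Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the massless Dirac operator in $\R^d$, $d\ge 2$, with a potential of canonical form, we prove that the wave operators exist whenever $|V|^2|x|^{1-d}$ is integrable at infinity. They need not be complete. Without the canonical form, the a.c. spectrum can be empty even if $|V(x)|\le C|x|^{-\gamma}$ with some $\gamma>1/2$. The same construction applies to the Schr\"odinger operator.
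\end{abstract}

\section{Introduction}

The subject of this paper is the massless Dirac operator with a slowly decaying potential,
\begin{equation}
H=H_0+V,\qquad H_0=-i\alpha\cdot\nabla,\qquad x\in\R^d,\quad d\ge2 .
\end{equation}
The Hermitian $m\times m$ matrices $\alpha_1,\dots,\alpha_d,\beta$ anticommute and have square $1$. Write $r=|x|$, $\omega=x/r$, and let $\Sigma$ be the unit sphere. The orthogonal projections
\[
\Pi_\pm=\Pi_\pm(\omega)=(1\pm\alpha\cdot\omega)/2
\]
select the outgoing and the incoming polarizations. We call a Hermitian matrix-function $V$ \emph{canonical} if it anticommutes with $\alpha\cdot\omega$, that is, if $\Pi_+V\Pi_+=\Pi_-V\Pi_-=0$. Examples are $V=v\beta$ with real $v$, and magnetic potentials $V=\alpha\cdot A$ with $x\cdot A=0$.

Let $\Omega$ be an open set containing $\{r\ge r_0\}$, possibly $\Omega=\R^d$, and let $V\in L^2_{loc}(\Omega)$ be Hermitian. By $H$ we mean any self-adjoint extension in $[L^2(\Omega)]^m$ of $H_0+V$ from $C_0^\infty(\Omega)$ such that
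\begin{equation}\label{local}
\varphi D(H)\subset D(H),\qquad [H,\varphi]=-i\alpha\cdot\nabla\varphi
\end{equation}
for all smooth $\varphi$ whose gradient has compact support in $\{r>r_0\}$. This is automatic if $V$ is locally bounded in $\{r>r_0\}$. The operator $H_0$ always acts on $\R^d$. Our main result is the following.

\begin{theorem}\label{main}
Let $V$ be canonical and
\begin{equation}\label{L2}
\int_{r>r_0}\frac{|V(x)|^2}{|x|^{d-1}}\,dx<\infty .
\end{equation}
Then the wave operators
\[
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}\chi_\Omega e^{-itH_0}
\]
exist and are isometric. In particular, the a.c. spectrum of $H$ has infinite multiplicity almost everywhere on $\R$.
\end{theorem}

Condition (\ref{L2}) comes from Simon's conjecture for Schr\"odinger operators \cite{Sim}. Denisov \cite{D1} proved that it implies $\sigma_{ac}(H)=\R$ when $d=3$, $\Omega$ is the exterior of a ball, and $V=v\beta$ is bounded. He left the existence of wave operators open, and we know of no later improvement of his theorem. For $d=1$, wave operators were constructed in \cite{CK,D2,Bes}. In higher dimensions, they are known for smooth long-range magnetic fields in the gauge $x\cdot A=0$ \cite{LT}. They are also known for the wave equation in $\R^3$ with an oscillating coefficient whose suprema over unit shells are square summable \cite{D5}. Theorem \ref{main} needs no smoothness, boundedness or pointwise decay. Its proof combines the classical bound for the flux through a light cone with the duality argument of Kato's smooth theory \cite{K2}.

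One would like to add that $W_\pm$ are complete, and to drop the canonical form. We show that neither can be done, even under pointwise decay.

First, if $V$ is canonical and $|V|\le C(1+r)^{-\gamma}$ with $\gamma>1/2$, then $\Ran W_+$ consists exactly of the states that keep up with the light front (Theorem \ref{range}). For every $\gamma<1$ there can be other a.c. states (Theorem \ref{incomplete}). For Schr\"odinger operators, additional scattering channels created by an anisotropic potential were found by Yafaev \cite{Y1}.

Second, there are $\gamma>1/2$ and a real function $Q$ with $|Q|\le(1+r)^{-\gamma}$ such that neither $H_0+Q(1+\beta)/2$ nor $-\Delta+Q$ has any a.c. spectrum (Theorem \ref{counter}). The closest work is that of Becker and Yang \cite{BY}, who recently disproved Simon's conjecture. Their bounded potential satisfies (\ref{L2}) even with an extra weight $r^\sigma$, $\sigma<1/3$, and gives pure point spectrum. No pointwise decay is asserted in their theorem. We take from \cite{BY} the scheme of an adiabatic angular lens followed by barriers, and the use of compactly supported approximate solutions. Our addition is to send different energies in different directions. Each direction then has to reflect only a narrow band of energies, and a barrier lower than $r^{-1/2}$ can do that. For the history of the pointwise problem, see \cite{D4}.

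Section 2 treats the wave operators. Section 3 contains two one-dimensional lemmas, and in Section 4 we use them to construct $Q$.

Throughout, $|V|$ is the operator norm of a matrix, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the inner product of $L^2$, and $\chi_A$ is the characteristic function of $A$ (for $A=\Omega$, also the restriction to $\Omega$). We put $\langle z\rangle=(1+|z|^2)^{1/2}$ and $\T=\R/2\pi\mathbb{Z}$. The symbol $B_\rho$ denotes the ball $\{r<\rho\}$.

\section{Wave operators for multidimensional Dirac operator}

The first lemma says that the incoming part of any solution is square integrable near an outgoing light cone. It holds for every potential.

\begin{lemma}\label{flux}
For $a>0$, $t_a=r_0+a+1$ and all $\psi\in [L^2(\Omega)]^m$,
\[
\int_{t_a}^\infty\bigl\|\chi_{\{|r-t|\le a\}}\Pi_-e^{-itH}\psi\bigr\|^2dt\le(a+1)\|\psi\|^2 .
\]
\end{lemma}

Proof. Take a smooth nondecreasing $\varphi$ with $0\le\varphi\le2a+2$, such that $\varphi'=1$ on $[-a,a]$ and $\varphi'$ is supported in $(-a-1,a+1)$. Let $\psi\in D(H)$ and $\psi(t)=e^{-itH}\psi$. By (\ref{local}), for $t\ge t_a$,
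\[
\frac{d}{dt}\bigl(\varphi(r-t)\psi(t),\psi(t)\bigr)
=\bigl(\varphi'(r-t)(\alpha\cdot\omega-1)\psi(t),\psi(t)\bigr).
\]
Since $\alpha\cdot\omega-1=-2\Pi_-$, integration gives the bound. It extends to all $\psi$ by density. $\blacksquare$

Let $\mathcal K$ be the space of $F\in[L^2(\R\times\Sigma)]^m$ with $\Pi_+(\omega)F(s,\omega)=F(s,\omega)$. Put
\[
(J_tF)(x)=r^{-(d-1)/2}F(r-t,\omega).
\]
Then $\|J_t\|\le1$ and $\|\chi_\Omega J_tF\|\to\|F\|$ as $t\to+\infty$. The next lemma is the usual translation representation of free waves \cite{LP}.

\begin{lemma}\label{free}
For every $f\in[L^2(\R^d)]^m$ there is $F\in\mathcal K$ such that $\|F\|=\|f\|$ and $\|e^{-itH_0}f-J_tF\|\to0$ as $t\to+\infty$.
\end{lemma}

Proof. By density, assume $\hat f\in C_0^\infty(\R^d\setminus\{0\})$. Splitting $\hat f(\xi)$ along the eigenspaces of $\alpha\cdot\xi$, we get
\[
e^{-itH_0}f(x)=\int_\R e^{-i\lambda t}\int_\Sigma e^{i\lambda x\cdot\theta}h(\lambda,\theta)\,d\theta\,d\lambda,
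\]
where $h=\Pi_+(\theta)h$ is smooth and has compact support in $\lambda\ne0$. By stationary phase, the inner integral equals
\[
r^{-(d-1)/2}\bigl(c_+(\lambda)e^{i\lambda r}h(\lambda,\omega)+c_-(\lambda)e^{-i\lambda r}h(\lambda,-\omega)\bigr)+O(r^{-(d+1)/2})
\]
with scalar $c_\pm$. The first term produces $J_tF$ with $F\in\mathcal K$. The second produces $r^{-(d-1)/2}F_-(r+t,\omega)$ with $F_-\in L^2$, which tends to zero. The remainder is bounded in $L^2(\R^d)$ uniformly in $\lambda$, so its contribution tends to zero by the Riemann--Lebesgue lemma. $\blacksquare$

\begin{lemma}\label{alg}
If $F\in\mathcal K$ is smooth and compactly supported, then for large $t$
\[
(H_0-i\partial_t)J_tF=-ir^{-(d+1)/2}(\mathcal DF)(r-t,\omega),\qquad
\mathcal D=\alpha\cdot\nabla_\Sigma-\frac{d-1}2 ,
\]
and $\Pi_+\mathcal DF=0$.
\end{lemma}

Proof. The formula follows from $\nabla=\omega\partial_r+r^{-1}\nabla_\Sigma$ and $(\alpha\cdot\omega)F=F$. Apply $\alpha\cdot\nabla_\Sigma$ to the last identity. Since $\omega\cdot\nabla_\Sigma=0$, the anticommutation relations give
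\[
(d-1)F-(\alpha\cdot\omega)\,\alpha\cdot\nabla_\Sigma F=\alpha\cdot\nabla_\Sigma F .
\]
That is, $\Pi_+\alpha\cdot\nabla_\Sigma F=\frac{d-1}2F$. $\blacksquare$

We now prove a statement that contains Theorem \ref{main}. It imposes no condition at infinity on $\Pi_-V\Pi_-$.

\begin{theorem}\label{general}
Assume that
\begin{equation}\label{cond}
\int_{r>r_0}\frac{|\Pi_-V\Pi_+|^2}{r^{d-1}}\,dx<\infty,\qquad
\sum_{n>r_0}\left(\int_{n<r<n+1}\frac{|\Pi_+V\Pi_+|^2}{r^{d-1}}\,dx\right)^{1/2}<\infty .
\end{equation}
Then $W_+$ exists and is isometric. If (\ref{cond}) holds only with the integrals restricted to the cone over a nonempty open set $\mathcal O\subset\Sigma$, then the a.c. spectrum of $H$ still has infinite multiplicity almost everywhere on $\R$.
\end{theorem}

Proof. Let $F\in\mathcal K$ be smooth, with compact support in $(-a,a)\times\mathcal O$. In the first case, $\mathcal O=\Sigma$. For $t\ge t_a$, Lemma \ref{alg} gives
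\[
(H-i\partial_t)J_tF=e_+(t)+e_-(t),
\]
where
\[
e_+=\Pi_+V\Pi_+J_tF,\qquad e_-=\Pi_-V\Pi_+J_tF-ir^{-(d+1)/2}(\mathcal DF)(r-t,\omega).
\]
Both terms are supported in $\{|r-t|\le a\}$, and $e_-=\Pi_-e_-$. Since $F$ and $\mathcal DF$ are bounded, (\ref{cond}) implies $\|e_+(t)\|\in L^1(t_a,\infty)$ and $\|e_-(t)\|\in L^2(t_a,\infty)$. For every $\psi$,
\[
\frac d{dt}(e^{itH}J_tF,\psi)=i(e_+(t),e^{-itH}\psi)+i\bigl(e_-(t),\chi_{\{|r-t|\le a\}}\Pi_-e^{-itH}\psi\bigr).
\]
Integrate, apply the Cauchy--Schwarz inequality and Lemma \ref{flux} to the last term, and take the supremum over $\|\psi\|=1$. We obtain
\[
\|e^{it_2H}J_{t_2}F-e^{it_1H}J_{t_1}F\|\le\int_{t_1}^{t_2}\|e_+\|\,dt+\left((a+1)\int_{t_1}^{t_2}\|e_-\|^2dt\right)^{1/2}.
\]
Hence $\mathcal UF=\lim_{t\to+\infty}e^{itH}\chi_\Omega J_tF$ exists. By density, it exists for all $F\in\mathcal K$ that vanish for $\omega\notin\mathcal O$. The map $\mathcal U$ is isometric, and $e^{-i\tau H}\mathcal UF=\mathcal U[F(\cdot-\tau,\cdot)]$. So $H$ has a part unitarily equivalent to $-i\partial_s$ on the space of such $F$. That operator has Lebesgue spectrum of infinite multiplicity. If $\mathcal O=\Sigma$, then $W_+f=\mathcal UF$ with $F$ from Lemma \ref{free}. $\blacksquare$

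Replacing $(\alpha,V)$ by $(-\alpha,-V)$ reverses time and interchanges $\Pi_\pm$. Thus Theorem \ref{main} follows. For Schr\"odinger operators, conditions imposed in a cone were considered in \cite{SS}.

\begin{theorem}\label{range}
Let $V$ be canonical and $\sum_{n>r_0}\sup_{n\le r\le n+1}|V|^2<\infty$. Then, for all $\psi$ and $a>0$,
\begin{equation}\label{front}
\lim_{t\to+\infty}\bigl\|\chi_{\{|r-t|\le a\}}\bigl(e^{-itH}\psi-e^{-itH_0}W_+^*\psi\bigr)\bigr\|=0 .
\end{equation}
Consequently, $\psi\in\Ran W_+$ if and only if
\[
\lim_{a\to\infty}\lim_{t\to+\infty}\|\chi_{\{|r-t|\le a\}}e^{-itH}\psi\|=\|\psi\| .
\]
\end{theorem}

Proof. Formula (\ref{front}) is clear on $\Ran W_+$, so let $\psi\perp\Ran W_+$. Take a real $\varphi\in C_0^\infty(-a,a)$ and a Schwartz function $g$. Put $\psi(t)=e^{-itH}\psi$ and $u(t)=e^{-itH_0}g$. Since $V=V\Pi_-+\Pi_-V$,
\[
(H-i\partial_t)(\varphi(r-t)u)=2i\varphi'\Pi_-u+\varphi V\Pi_-u+\varphi\Pi_-Vu .
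\]
Let $p_\psi(t)$ and $p_u(t)$ be the norms of $\Pi_-\psi(t)$ and $\Pi_-u(t)$ on $\{|r-t|\le a\}$, and let $v(t)$ be the supremum of $|V|$ on this set. Then
\[
\left|\frac d{dt}(\psi(t),\varphi(r-t)u(t))\right|\le C\bigl(p_\psi p_u+vp_u\|\psi\|+vp_\psi\|g\|\bigr).
\]
The functions $p_\psi$ and $v$ are square integrable at infinity. By Lemma \ref{flux} for $H_0$, the $L^2$ norm of $p_u$ is at most $C\|g\|$. So the integral of the right side over $(t_1,\infty)$ is $o(1)\|g\|$ as $t_1\to\infty$, uniformly in $g$. Therefore $e^{itH_0}\varphi(r-t)\psi(t)$ converges in norm to some $f$, and
\[
(\varphi(r-t)\psi(t),\psi(t))\to(W_+f,\psi)=0 .
\]
As $a$ and $\varphi$ are arbitrary, (\ref{front}) follows. By Lemma \ref{free}, the double limit in the theorem equals $\|W_+^*\psi\|$. $\blacksquare$

\begin{theorem}\label{incomplete}
For every $\gamma\in(1/2,1)$ there is a smooth real $v$ on $\R^d$ with $|v|\le C\langle x\rangle^{-\gamma}$ such that $H=H_0+v\beta$ has an infinite-dimensional a.c. subspace orthogonal to $\Ran W_+$.
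\end{theorem}

Proof. We build waves that are trapped in one variable by a potential of Wigner--von Neumann type and travel slower than light. Write $x=(y,z)\in\R\times\R^{d-1}$, and put
\[
\varepsilon=\langle z\rangle^{-\gamma},\quad Y=\varepsilon y,\quad w=\tanh Y,\quad g=1/\cosh Y,\quad
v=2\varepsilon w\cos(2y)\,\chi(y/\langle z\rangle),
\]
where $\chi\in C_0^\infty(-2,2)$ equals $1$ on $[-1,1]$. Then $|v|\le C\langle x\rangle^{-\gamma}$. Let $\delta=\min(2\gamma-1,1-\gamma)$. We write $\equiv$ for equality up to terms bounded by $C\langle z\rangle^{-1-\delta}\sqrt\varepsilon\,e^{-|Y|/2}$.

The matrix $\Gamma=i\alpha_1\beta$ is a Hermitian involution. It anticommutes with $\alpha_1$ and commutes with $\alpha_2,\dots,\alpha_d$. Fix a unit vector $\e$ with $\Gamma\e=\e$. We have
\[
H^2=-\Delta+v^2-i(\alpha\cdot\nabla v)\beta .
\]
Where the cutoff equals $1$, the function $-\partial_yv$ is $4\varepsilon w\sin2y+O(\varepsilon^2)$, while $v^2$ and $\nabla_zv$ are $O(\varepsilon^2)$. Elsewhere, $|Y|\ge\langle z\rangle^{1-\gamma}$. Hence, for a scalar $U$ with $|U|\le C\sqrt\varepsilon\langle Y\rangle e^{-|Y|}$,
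\[
H^2(U\e)\equiv(L+1-\Delta_z)U\,\e,\qquad L=-\partial_y^2-1+4\varepsilon w\sin2y .
\]
For $h=h(Y)$, up to terms of order $\varepsilon^2$,
\begin{align*}
L(h\cos y)&=2\varepsilon(h'+wh)\sin y+2\varepsilon wh\sin3y,\\
L(h\sin y)&=-2\varepsilon(h'-wh)\cos y-2\varepsilon wh\cos3y,\\
L(\varepsilon he^{\pm3iy})&=8\varepsilon he^{\pm3iy}.
\end{align*}
Define
\[
A_0=\sqrt\varepsilon\,g\left(\cos y-\frac{\varepsilon w}4\sin3y\right),\qquad
A_1=\sqrt\varepsilon\,\frac{Yg}2\left(\sin y+\frac{\varepsilon w}4\cos3y\right).
\]
Since $g'=-wg$, we get, with $B=\sqrt\varepsilon\,(g/2+Yg')\cos y$,
\[
LA_0\equiv0,\qquad LA_1\equiv-2\varepsilon B,\qquad\nabla_zA_0\equiv\varepsilon^{-1}(\nabla\varepsilon)B .
\]
For $1<|p|<2$, put
\[
E(p)=\langle p\rangle,\qquad U_p=e^{ip\cdot z}\bigl(A_0-i\varepsilon^{-2}(p\cdot\nabla\varepsilon)A_1\bigr).
\]
Note that $\varepsilon^{-2}\nabla\varepsilon=O(\langle z\rangle^{\gamma-1})$, and that each $z$-derivative gains a factor $\langle z\rangle^{-1}$. The terms with $B$ cancel, and $(H^2-E(p)^2)U_p\e$ is $e^{ip\cdot z}$ times a quadratic polynomial in $p$ with coefficients $\equiv0$.

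For $a\in C_0^\infty(\{1<|p|<2\})$, let
\[
\Phi=\int a(p)e^{ip\cdot z-itE(p)}dp,\qquad u(t)=(H+i\partial_t)\int a(p)e^{-itE(p)}U_p\e\,dp .
\]
Since $1/2<|\nabla E|<0.9$, the function $\Phi$ and its derivatives decay faster than any power of $t+|z|$ outside $t/2<|z|<0.9\,t$. It follows that $\|(H-i\partial_t)u\|=O(t^{-1-\delta})$. So $\mathcal Va=\lim_{t\to+\infty}e^{itH}u(t)$ exists. Up to $o(1)$ in $L^2$,
\[
u=\sqrt\varepsilon\,g\left[i\Phi\sin y\;\alpha_1\e+\cos y\,\Bigl(i\partial_t-i\sum_{j\ge2}\alpha_j\partial_j\Bigr)\Phi\,\e\right].
\]
The two terms lie in different eigenspaces of $\Gamma$. Thus $C^{-1}\|a\|\le\|\mathcal Va\|\le C\|a\|$, and $\mathcal V$ extends to all $a\in L^2(\{1<|p|<2\})$. We have $e^{-i\tau H}\mathcal V=\mathcal Ve^{-i\tau E}$, and multiplication by $E(p)$ is an a.c. operator. So $\Ran\mathcal V$ lies in the a.c. subspace of $H$. Finally, the norm of $u(t)$ on $\{r>0.95\,t\}$ tends to zero. By Lemma \ref{free}, $\Ran\mathcal V\perp\Ran W_+$. $\blacksquare$

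\section{One-dimensional equations with a parameter}

Fix a compact interval $I\subset(0,\infty)$. Let $\kappa=\kappa(k)$ be one of the two functions $\kappa(k)=1$ and $\kappa(k)=k$. Put $X(k)=\ell\kappa(k)/k^2$, where the constant $\ell>0$ is so small that $X\le1$ on $I$. Notice that $X'<0$. Below, $K$ is a large integer, and constants may depend on $I$.

Consider the equation
\begin{equation}\label{par}
2ik\,\partial_\tau w=-\partial_y^2w+\kappa W(\tau,y)w,\qquad y\in\T,\quad\tau\le0 .
\end{equation}
The next lemma gives a single potential that moves the constant function, for every $k$, into a small neighborhood of $X(k)$.

\begin{lemma}\label{lens}
There is an absolute integer $\nu$ with the following property. For all large $K$ there is a real $W\in C_0^\infty((-K^\nu,-K^{-\nu})\times\T)$ with $|W|\le K^\nu$ such that, for every $k\in I$, the solution of (\ref{par}) equal to $1$ for $\tau\le-K^\nu$ satisfies
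\[
\|w(0,\cdot)-e^{i\varphi}g\|\le C/K .
\]
Here $\varphi\in\R$, and $g$ is real, smooth and supported in $\{|y-X(k)|\le K^{-2}\}$. Moreover, $w$, $g$ and their derivatives of order at most two are bounded by $K^\nu$.
\end{lemma}

Proof. Put $A=K^{12}$, $T=K^{25}$, $h=K^{-13}$. We first define a piecewise smooth $W$ on $[-T-2h,0]$, in two steps.

The first step is an adiabatic compression, cf. \cite{K1,BY}. Let $L_a=-\partial_y^2+a(1-\cos y)$ on $\T$, with $a\ge0$. Its lowest eigenvalue $\lambda_a$ is simple. As $a\to\infty$, the two lowest eigenvalues are asymptotic to $\sqrt{a/2}$ and $3\sqrt{a/2}$ (Mathieu's equation, \cite[\S28.8]{NIST}). So the gap between them is bounded below for $a\ge0$. Let $\psi_a>0$ be the ground state with $\|\psi_a\|^2=2\pi$, so that $\psi_0=1$. Since $\partial_a\psi_a\perp\psi_a$, there is a unique $\xi_a\perp\psi_a$ with $(L_a-\lambda_a)\xi_a=\partial_a\psi_a$. The gap and the bound $\|\partial_aL_a\|\le2$ give $\|\xi_a\|+\|\partial_a\xi_a\|\le C$.

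On $[-T-2h,-2h]$, set
\[
W=AT^{-1}(\tau+T+2h)(1-\cos y).
\]
Then the right side of (\ref{par}) is $L_{a(\tau)}w$, where $\dot a=\kappa A/T$. The function
\[
\exp\Bigl(-\frac i{2k}\int_{-T-2h}^\tau\lambda_{a}\Bigr)\,(\psi_a+2ik\dot a\,\xi_a)
\]
solves (\ref{par}) with an error of norm $4k^2\dot a^2\|\partial_a\xi_a\|$. By unitarity, $w(-2h)$ differs from a unimodular multiple of $\psi=\psi_{\kappa A}$ by at most $CA^2/T=C/K$.

Next, $\kappa A\int(1-\cos y)\psi^2\le2\pi\lambda_{\kappa A}\le C\sqrt A$. So the norm of $\psi$ on $\{|y|>K^{-2}/2\}$ is at most $C/K$. Multiplying $\psi$ by a cutoff, we get a real $g_0$ supported in $\{|y|\le K^{-2}\}$ with $\|g_0-\psi\|\le C/K$. The equation for $\psi$ gives $\|g_0''\|\le CA$.

The second step is a translation that depends on $k$. Let $\sigma$ be a smooth real function on $\T$ with $\sigma(y)=y$ on $[-2,2]$. Set $W=F(\tau)\sigma(y)$, where $F=-2\ell h^{-2}$ on $(-2h,-h)$ and $F=2\ell h^{-2}$ on $(-h,0)$. Solve
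\[
\dot P=-\frac{\kappa F}{2k},\qquad\dot S=\frac Pk,\qquad\dot\phi=-\frac{P^2}{2k}
\]
with zero data at $\tau=-2h$. Then $P(0)=0$, and $S$ increases from $0$ to $S(0)=X(k)\le1$. The function $e^{i(\phi+Py)}g_0(y-S)$ solves (\ref{par}) with an error of norm $\|g_0''\|$. Since $hA=1/K$, the required estimate holds with $g=g_0(\cdot-X(k))$.

Finally, multiply $W$ by a smooth cutoff in $\tau$ that vanishes within distance $K^{-28}$ of the points $-T-2h,-2h,-h,0$, and equals $1$ beyond distance $2K^{-28}$. As $|W|\le CK^{26}$, this changes $w(0)$ by $O(K^{-2})$. Each derivative of $W$ and $g$ is now bounded by a fixed power of $K$. Since $W$ is real,
\[
\frac d{d\tau}\|\partial_y^jw\|\le C\|W(\tau,\cdot)\|_{C^j}\|w\|_{H^{j-1}} .
\]
By induction, each Sobolev norm of $w$ is bounded by a fixed power of $K$. The equation then bounds the derivatives in $\tau$. None of the exponents depends on $I$. $\blacksquare$

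The second lemma gives a low barrier that reflects a band of width $1/K$. Fix a nonzero $\chi_0\in C_0^\infty(0,1)$ with $\chi_0(u)=\chi_0(1-u)\ge0$. Let $R\ge K^2$ be a multiple of $K$, and let $\xi_n$ be independent and uniformly distributed on $\T$. For $k_0\in I$, define
\begin{equation}\label{theta}
\Theta_{k_0}(r)=\varepsilon\sum_{n=0}^{R/K-1}\chi_0(r/K-n)\sin(2k_0r+\xi_n),\qquad
\varepsilon=\left(\frac{\log K}{KR}\right)^{1/2}.
\end{equation}
Put $\Lambda=\exp(3(\log K)^{2/3})$, and note that $\Lambda=K^{o(1)}$.

\begin{lemma}\label{mirror}
Let $k\in I$ and $|k-k_0|\le1/(2K)$. With probability $1-o(1)$ as $K\to\infty$, uniformly in $k,k_0,R$, the equation
\[
-Z''+\kappa\,\Theta_{k_0}'Z=k^2Z
\]
has a real solution whose amplitude $\rho=(Z^2+Z'^2/k^2)^{1/2}$ satisfies
\[
\rho=1\ \text{ for } r\le0,\qquad\rho\le\Lambda\ \text{ for all }r,\qquad\rho\le K^{-c}\ \text{ for }r\ge R .
\]
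Here $c=c(I)>0$.
\end{lemma}

Proof. We use Pr\"ufer variables and a martingale, as in \cite{KLS}. Consider the solution $Z=\rho\sin\theta$, $Z'=k\rho\cos\theta$ with $\rho(0)=1$ and $\theta(0)=0$. With $p=\kappa\Theta_{k_0}'/(2k)$,
\[
(\log\rho)'=p\sin2\theta,\qquad\theta'=k-p+p\cos2\theta .
\]
Put $\mu=\varepsilon K=o(1)$. On the block $[nK,(n+1)K]$, we have $\int|p|\le C\mu$, and the primitive of $p$ is $O(\mu/K)$. Let $\theta_0=\theta(nK)+k(r-nK)$. On this block, $\theta-\theta_0=O(\mu)$, and therefore
\[
\theta-\theta_0=\int_{nK}^rp\cos2\theta_0+O(\mu^2+\mu/K).
\]
So the increment of $\log\rho$ over the block is
\[
\Delta_n=\int p\sin2\theta_0+\left(\int p\cos2\theta_0\right)^2+o(\mu^2).
\]
Condition on $\xi_0,\dots,\xi_{n-1}$, which fixes $\theta_0$. The first integral has mean zero. The second equals $\varepsilon\Re(e^{i\xi_n}z)$, where $z$ does not depend on $\xi_n$ and
\[
|z|=\frac{\kappa k_0K}{2k}\left|\int_0^1\chi_0(u)e^{2i(k_0-k)Ku}du\right|+O(1).
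\]
The phase in the last integral is at most $1$ in absolute value, so $|z|\ge C^{-1}K$. Hence the conditional mean of $\Delta_n$ is at least $c_1\mu^2$ with $c_1>0$, while $|\Delta_n|\le C\mu$.

Since $(R/K)\mu^2=\log K$, we get $\log\rho(nK)=D_n+M_n$, where $D_n$ increases, $D_{R/K}\ge c_1\log K$, and $M_n$ is a martingale of variance at most $C\log K$. By Doob's inequality, $\max|M_n|\le(\log K)^{2/3}$ with probability $1-o(1)$. On this event, $\rho(R)\ge K^{c_1/2}$ and $\rho(r)\le\Lambda\rho(R)$ for all $r$. Divide $Z$ by $\rho(R)$ and make the reflection $r\mapsto R-r$. This reflection preserves the law of $\Theta_{k_0}'$. $\blacksquare$

\section{Multidimensional operators without a.c. spectrum}

\begin{theorem}\label{counter}
Let $d\ge2$ and $0<\eta<1/4$. There are $\gamma>1/2$ and a real $Q\in C^\infty(\R^d)$ with $|Q|\le(1+r)^{-\gamma}$ such that the operators
\[
H_0+Q\,\frac{1+\beta}2\qquad\text{and}\qquad-\Delta+Q
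\]
on $\R^d$ have no a.c. spectrum. The first of them is unitarily equivalent to $H_0+V$ with a smooth Hermitian $V$ such that
\[
|V|\le C(1+r)^{-\gamma},\qquad|\Pi_+V\Pi_+|\le(1+r)^{-1+\eta}.
\]
\end{theorem}

Thus the second condition in (\ref{cond}) is sharp on the power scale: it allows $|\Pi_+V\Pi_+|\le Cr^{-1-\eta}$, and $r^{-1+\eta}$ cannot be allowed.

Both operators will be reduced to
\[
\mathcal P_Q(k)=-\Delta+\kappa(k)Q-k^2 .
\]
For $\kappa(k)=k$, this is the pencil studied in \cite{D3}. We begin with standing waves for a compactly supported potential.

\begin{lemma}\label{inner}
Let $Q_0,f\in C_0^\infty(\R^d)$, with $Q_0$ real, and let $k>0$. There is a closed countable set $\mathcal Z\subset\T$ such that, for $\theta\notin\mathcal Z$, the equation $\mathcal P_{Q_0}(k)U_\theta=f$ has a smooth solution with
\[
r^{(d-1)/2}U_\theta=b(\omega)\sin(kr+\theta)+O(1/r),\qquad b\in C^\infty(\Sigma).
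\]
The radial derivative of the remainder is also $O(1/r)$. These bounds, $\|b\|_{C^2}$ and the local $L^2$ norms of $U_\theta$ are uniform on compact subsets of $\T\setminus\mathcal Z$.
\end{lemma}

Proof. Let $B$ be a ball containing the supports, and let $G=(-\Delta-k^2-i0)^{-1}$. For $q\in L^2(B)$,
\[
r^{(d-1)/2}Gq=e^{ikr}(\mathcal Tq)(\omega)+O(1/r),
\]
where $\mathcal Tq$ is a constant multiple of $\hat q(k\omega)$. For $a\in C^\infty(\Sigma)$, a constant multiple $\mathcal Ea$ of $\int_\Sigma e^{-ikx\cdot\omega'}a(\omega')d\omega'$ satisfies, by stationary phase,
\[
r^{(d-1)/2}\mathcal Ea=e^{-ikr}a+e^{ikr}\mathcal Sa+O(1/r),\qquad(\mathcal Sa)(\omega)=i^{1-d}a(-\omega).
\]
Both expansions can be differentiated in $r$. Since $\mathcal S^4=1$, the operator
\[
G_\zeta=G+\zeta\,\mathcal E(1-\zeta\mathcal S)^{-1}\mathcal T
\]
is analytic for $\zeta^4\ne1$. It is a right inverse of $-\Delta-k^2$, and
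\[
r^{(d-1)/2}G_\zeta q=(e^{ikr}+\zeta e^{-ikr})(1-\zeta\mathcal S)^{-1}\mathcal Tq+O(1/r).
\]
The operator $\kappa Q_0G_\zeta$ is compact in $L^2(B)$. At $\zeta=0$, the operator $1+\kappa Q_0G_\zeta$ is invertible, by Rellich's uniqueness theorem and unique continuation (see \cite{Y2}). By the analytic Fredholm theorem, it is invertible outside a discrete subset of $\{\zeta^4\ne1\}$. Take $\zeta=-e^{-2i\theta}$ and $U_\theta=G_\zeta(1+\kappa Q_0G_\zeta)^{-1}f$. $\blacksquare$

\begin{lemma}\label{step}
For $0<\eta<1/4$ there is $\gamma\in(1/2,3/4)$, depending on $\eta$ only, with the following property. Let $Q_0,f$ be as in Lemma \ref{inner}, let $I,\kappa$ be as in Section 3, and let $\delta>0$, $\rho>1$. Then there are $\rho'>\rho$ and real $Q_1,\Theta\in C_0^\infty(\{\rho<r<\rho'\})$ with
\begin{equation}\label{size}
|Q_1|\le\delta r^{-1+\eta},\qquad|\nabla\Theta|\le\delta r^{-\gamma},
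\end{equation}
such that, for all $k\in I$ outside a set of measure less than $\delta$, some $U\in C_0^\infty(B_{\rho'})$ satisfies
\begin{equation}\label{approx}
(1+\|U\|)\,\|\mathcal P_{Q_0+Q_1+\partial_r\Theta}(k)U-f\|<\delta .
\end{equation}
\end{lemma}

Proof. {\it The potential.} Take $\nu$ and $W$ from Lemma \ref{lens}. Let $N$ be a large integer, depending only on $\nu$ and $\eta$. Put
\[
M=K^N,\quad R_0=M^2K^{-\nu},\quad R=M^2K^{\nu+1},\quad\gamma=\frac12+\frac1{3(2N+\nu+1)},
\]
and $\rho'=7R$. We will let $K\to\infty$. The symbol $K^*$ stands for powers of $K$ whose exponents depend on $\nu$ only.

Let $\vartheta=\arccos\omega_1$, so that $|\nabla_\Sigma\vartheta|=1$ and $\Delta_\Sigma\vartheta=(d-2)\cot\vartheta$. Choose smooth $\chi,\tilde\chi:\Sigma\to[0,1]$ that vanish near the poles $\omega_1=\pm1$ and equal $1$ outside the polar caps of radius $K^{-2\nu-3}$. We can arrange that $\tilde\chi=1$ on the support of $\chi$, and that their derivatives up to order two are $O(K^*)$.

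Split $I$ into intervals $I_j$ with centers $k_j$ and lengths between $1/(2K)$ and $1/K$. Choose smooth $\chi_j:\T\to[0,1]$, with $|\chi_j'|\le CK^2$, supported inside $X(I_j)$ and equal to $1$ there except within distance $K^{-2}$ of the endpoints. Call $k\in I_j$ \emph{good} if $\chi_j=1$ on $\{|y-X(k)|\le K^{-2}\}$. The other $k$ form a set of measure $O(1/K)$.

Let $s$ be uniformly distributed on $[0,R]$ and independent of the phases $\xi_n$ in (\ref{theta}). Define
\[
Q_1=\tilde\chi(\omega)\frac{M^2}{r^2}W\Bigl(-\frac{M^2}r,M\vartheta\Bigr),\qquad
\Theta=\tilde\chi(\omega)\sum_j\chi_j(M\vartheta)\,\Theta_{k_j}(r-3R-s).
\]
The function $Q_1$ is supported in $R_0<r<R$, and $|Q_1|\le K^{2\nu}/r$. This is $o(r^{-1+\eta})$ if $(2N-\nu)\eta>2\nu$. The function $\Theta$ is supported in $3R<r<5R$. The $\chi_j$ have disjoint supports and $R^{\gamma-1/2}=K^{1/3}$. So $|\nabla\Theta|\le C\varepsilon=o(R^{-\gamma})$ for large $N$. This proves (\ref{size}) for large $K$.

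{\it The approximate solution.} Fix $k\in I$, and consider those $K$ for which $k$ is good. Let $k\in I_j$. Take $w,g,\varphi$ from Lemma \ref{lens}, and $Z$ from Lemma \ref{mirror} with $k_0=k_j$. Define $\theta\in\T$ by
\[
Z(r-3R-s)=\sin(kr+\theta+\varphi),\qquad r\le3R .
\]
Then $\theta+ks$ does not depend on $s$, so the conditional density of $\theta$ is at most $1/\pi$ for large $K$. Thus, with probability as close to $1$ as we like, $Z$ exists and $\theta$ lies in a fixed compact subset of $\T\setminus\mathcal Z$. We work on this event. The constants below may depend on $k$, $Q_0$, $f$ and this compact set, but not on $K$.

Write $U=r^{-(d-1)/2}u$. The norm becomes that of $L^2(dr\,d\omega)$, and outside the support of $Q_0$ our operator becomes
\[
\mathcal L=-\partial_r^2+r^{-2}\Bigl(-\Delta_\Sigma+\frac{(d-1)(d-3)}4\Bigr)+\kappa(Q_1+\partial_r\Theta)-k^2 .
\]
With $U_\theta$ and $b$ from Lemma \ref{inner}, put
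\begin{align*}
u_0&=r^{(d-1)/2}U_\theta,\\
u_1&=b\chi\,\Im\bigl(e^{i(kr+\theta)}w(-M^2/r,M\vartheta)\bigr),\\
u_2&=b\chi\,g(M\vartheta)\,Z(r-3R-s).
\end{align*}
Let $u=u_0$ for $r\le R_0/2$. Using rescaled copies of one smooth radial cutoff, pass from $u_0$ to $u_1$ on $[R_0/2,R_0]$, from $u_1$ to $u_2$ on $[R,2R]$, and from $u_2$ to $0$ on $[5R,6R]$. Functions $F$ on $\T$ satisfy $\|F(M\vartheta)\|_{L^2(\Sigma)}\le C\|F\|_{L^2(\T)}$, and (\ref{par}) preserves the norm. Hence
\begin{equation}\label{normU}
\|U\|\le C\Lambda R^{1/2}.
\end{equation}

{\it The error.} The function $U_\theta$ is an exact solution for $r\le R_0$. There are five contributions to the error.

(i) $\mathcal Lu_1$ on $[R_0/2,2R]$. Apply $\mathcal L$ to $b\chi e^{ikr}w(-M^2/r,M\vartheta)$. The leading terms add up to
\[
b\chi e^{ikr}\frac{M^2}{r^2}\bigl(-2ik\,\partial_\tau w-\partial_y^2w+\kappa Ww\bigr)=0 .
\]
In the other terms, the angular derivatives produce at most one factor $M$. Also, $\partial_r^2[w(-M^2/r,\cdot)]=O(K^*r^{-2})$, because $M^2/r\le2K^\nu$. The conjugate wave is treated in the same way. So $\mathcal Lu_1=O(K^*Mr^{-2})$, and its norm is $O(K^*M^{-2})$. For large $N$ this is $O(K^{-1}R^{-1/2})$.

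(ii) $\mathcal Lu_2$ on $[R,6R]$. Since $k$ is good, $\partial_r\Theta=\Theta_{k_j}'(r-3R-s)$ on the support of $u_2$. Also, $Q_1=0$ here. Only the term with $r^{-2}$ survives, and it is bounded by $C\Lambda R^{-2}(M^2K^\nu+MK^*)$. For large $N$ its norm is $O(\Lambda K^{-1}R^{-1/2})$.

(iii) The commutator with the first cutoff. On $[R_0/2,R_0]$ we have $w=1$. By Lemma \ref{inner}, the $L^2(\Sigma)$ norms of $u_0-u_1$ and of its radial derivative are at most
\[
C\bigl(\|1-\chi\|_{L^2(\Sigma)}+R_0^{-1}\bigr)\le CK^{-\nu-3/2}.
\]
So the commutator has norm $O(R_0^{-1/2}K^{-\nu-3/2})=O(K^{-1}R^{-1/2})$.

(iv) The commutator with the second cutoff. On $[R,2R]$, since $g$ is real,
\[
u_1-u_2=b\chi\,\Im\bigl(e^{i(kr+\theta)}(w-e^{i\varphi}g)\bigr).
\]
Here $|w(-M^2/r,y)-w(0,y)|\le K^\nu M^2/R=1/K$. By Lemma \ref{lens}, this difference and its radial derivative are $O(1/K)$ in $L^2(\Sigma)$. So the commutator has norm $O(K^{-1}R^{-1/2})$.

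(v) The commutator with the last cutoff. By Lemma \ref{mirror}, its norm is $O(K^{-c}R^{-1/2})$.

Together with (\ref{normU}), these estimates bound the left side of (\ref{approx}) by
\[
C\Lambda^2(K^{-1}+K^{-c}),
\]
which tends to zero.

For each $K$, the triples $(k,(\xi_n),s)$ for which some $U\in C_0^\infty(B_{\rho'})$ satisfies (\ref{approx}) form an open set. Let $\pi_K(k)$ be the probability that there is no such $U$. We have shown that $\pi_K(k)\to0$ along those $K$ for which $k$ is good. By dominated convergence, $\int_I\pi_K\,dk\to0$. For large $K$, Fubini's theorem provides the required values of $\xi_n$ and $s$. $\blacksquare$

Proof of Theorem \ref{counter}. Fix a countable set of $f\in C_0^\infty(\R^d)$ that is dense in $L^2$. Consider the countably many tasks given by such an $f$, an interval $I=[1/j,j]$ with $j\ge2$, and one of the operators
\[
-\Delta+Q-k^2,\qquad-\Delta+kQ-k^2,\qquad-\Delta-kQ-k^2 .
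\]
List them so that each task occurs infinitely often. At step $n$, apply Lemma \ref{step} to the $n$-th task, with $\delta=2^{-n-2}$ and with the potential constructed so far in the role of $Q_0$. For the third operator, change the sign of the potential before and after applying the lemma. Take $\rho$ larger than the previous $\rho'$, so that later steps do not affect (\ref{approx}).

Summing over $n$, we get $Q=Q_1+\partial_r\Theta$ with $|Q|\le(1+r)^{-\gamma}$. By the Borel--Cantelli lemma, for each $f$, each of the three operators $\mathcal P$, and a.e. $k>0$, there are $U_n\in C_0^\infty$ with
\begin{equation}\label{seq}
(1+\|U_n\|)\,\|\mathcal PU_n-f\|\to0 .
\end{equation}

We use the following observation. Let $A$ be self-adjoint, $E\in\R$, and $(A-E)u=f+e$ with $(1+\|u\|)\|e\|\le\delta$. Then
\[
\|(A-E-ih)^{-1}f\|\le\|u\|+\|e\|/h\qquad(h>0).
\]
For $h=\delta(1+\|u\|)^{-2}\le\delta$, this gives $h\|(A-E-ih)^{-1}f\|^2\le4\delta$. As $h\downarrow0$, the left side tends to $\pi\mu_f'(E)$ for a.e. $E$, where $\mu_f$ is the spectral measure of $f$. So $\mu_f'(E)=0$ for a.e. $E$ at which such $u$ exist for every $\delta>0$.

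For $A=-\Delta+Q$, (\ref{seq}) now shows that there is no a.c. spectrum in $(0,\infty)$. The negative spectrum is discrete because $Q$ tends to zero.

Let $A=H_0+Q(1+\beta)/2$, $E=\pm k$, and let $\e$ be a constant vector with $\beta\e=\e$. Put $u_n=(H_0+E)(U_n\e)$. Since $\beta$ anticommutes with $H_0$,
\[
(A-E)u_n=(-\Delta+EQ-E^2)U_n\,\e .
\]
Pairing $\mathcal PU_n$ with $U_n$ gives $\|\nabla U_n\|\le C(1+\|U_n\|)$, and so $\|u_n\|\le C(1+\|U_n\|)$. By the observation, every $f\e$ is orthogonal to the a.c. subspace of $A$. Hence all vectors of that subspace satisfy $\beta\psi=-\psi$. If such a $\psi$ lies in $D(A)$, then $A\psi=H_0\psi$ belongs both to the a.c. subspace and to $\ker(\beta-1)$. So $A\psi=0$. An a.c. vector cannot be an eigenvector, and thus $\psi=0$.

Finally, $e^{i\Theta/2}Ae^{-i\Theta/2}=H_0+V$ with
\[
V=\tfrac12\bigl(Q(1+\beta)-\alpha\cdot\nabla\Theta\bigr),\qquad\Pi_+V\Pi_+=\tfrac12Q_1\Pi_+ .
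\]
The bounds on $V$ follow from (\ref{size}). $\blacksquare$

{\bf Remark.} The exponent $\gamma$ given by this proof is close to $1/2$, and we have not tried to optimize it. For $\gamma>1$, Theorem \ref{general} applies to every Hermitian $V$ with $|V|\le C(1+r)^{-\gamma}$. We do not know the critical exponent for non-canonical potentials, only that it lies in $(1/2,1]$. We also do not know whether a purely electric potential satisfying (\ref{L2}) can remove the a.c. spectrum of $H_0$.

\begin{thebibliography}{99}

\bibitem{BY} S. Becker, M. Yang, Lenses make many points: pure point spectrum disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

\bibitem{Bes} R. Bessonov, Szeg\H{o} condition and scattering for one-dimensional Dirac operators, Constr. Approx. 51 (2020).

\bibitem{CK} M. Christ, A. Kiselev, Scattering and wave operators for one-dimensional Schr\"odinger operators with slowly decaying nonsmooth potentials, Geom. Funct. Anal. 12 (2002).

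\bibitem{D1} S. Denisov, On the absolutely continuous spectrum of Dirac operator, Comm. Partial Differential Equations 29 (2004); arXiv:math-ph/0309033.

\bibitem{D2} S. Denisov, On the existence of wave operators for some Dirac operators with square summable potential, Geom. Funct. Anal. 14 (2004).

\bibitem{D3} S. Denisov, Schr\"odinger operators and associated hyperbolic pencils, J. Funct. Anal. 254 (2008); arXiv:0908.3682.

\bibitem{D4} S. Denisov, Multidimensional $L^2$ conjecture: a survey, arXiv:1203.4255.

\bibitem{D5} S. Denisov, Spatial asymptotics of Green's function for elliptic operators and applications: a.c. spectral type, wave operators for wave equation, arXiv:1707.00430.

\bibitem{K1} T. Kato, On the adiabatic theorem of quantum mechanics, J. Phys. Soc. Japan 5 (1950).

\bibitem{K2} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).

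\bibitem{KLS} A. Kiselev, Y. Last, B. Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, Comm. Math. Phys. 194 (1998).

\bibitem{LP} P. Lax, R. Phillips, Scattering Theory, Academic Press, 1967.

\bibitem{LT} M. Loss, B. Thaller, Short-range scattering in long-range magnetic fields: the relativistic case, J. Differential Equations 73 (1988).

\bibitem{NIST} F. Olver et al. (eds.), NIST Handbook of Mathematical Functions, Cambridge University Press, 2010.

\bibitem{SS} O. Safronov, G. Stolz, Absolutely continuous spectrum of Schr\"odinger operators with potentials slowly decaying inside a cone, J. Math. Anal. Appl. 326 (2007).

\bibitem{Sim} B. Simon, Schr\"odinger operators in the twenty-first century, in: Mathematical Physics 2000, Imperial College Press, 2000.

\bibitem{Y1} D. Yafaev, On the break-down of completeness of wave operators in potential scattering, Comm. Math. Phys. 65 (1979).

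\bibitem{Y2} D. Yafaev, Mathematical Scattering Theory: Analytic Theory, American Mathematical Society, 2010.

\end{thebibliography}

\end{document}
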